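\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,latexsym,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\pf}{{\it Proof:\quad}}
\newcommand{\dne}{\hfill $\Box$\vspace{0.3cm}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ap}{\operatorname{ap}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\begin{document}

\title{Deletion Errors and the Reconstruction\\ of Words from Short Subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When all but $k$ letters are deleted from a word of length $n$, in every possible way, the resulting multiset of erroneous patterns is the $k$-deck of the word. It is a problem from 1973 to find the least $k$ for which every word can be reconstructed from its $k$-deck. Since 1997 the best upper bound has been of order $\sqrt n$. Up to a logarithmic factor this is the limit of the method behind it, which uses only linear functions of the letters.

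\medskip
In this paper we show that there is an absolute constant $\varepsilon>0$ such that every sufficiently long word, over any alphabet, is determined by its subsequences of length $\lceil n^{1/2-\varepsilon}\rceil$. In terms of groups, distinct positive words which represent the same element of a free nilpotent group of large class $k$ have length at least $k^{2+\varepsilon}$. The proof combines congruences for subsequence counts, periodicity in words and bounds for integer points on curves.
\end{abstract}

\section{Introduction: Reconstruction in the Deletion\\ Error Graph}

Levenshtein and Siemons \cite{LS} describe reconstruction problems by means of {\it error graphs}. The vertices are the possible messages, the edges are single errors, and an unknown vertex has to be recovered from a collection of its erroneous patterns. One of their examples is the graph of all finite words, with insertions and deletions as errors. Here we ask how many deletions can occur in this graph before reconstruction becomes impossible.

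For distinct patterns the problem was solved by Levenshtein \cite{Lev}. In that model one cannot afford to lose half of the letters, as $(01)^k$ and $(10)^k$ have the same set of subsequences of length $k$. Beyond this point the information lies in the multiplicities. The {\it $k$-deck} of a word $x$ of length $n$ is the multiset of its $\binom nk$ subsequences of length $k$. Let $k(n)$ be the least $k$ such that distinct words of length $n$ have distinct $k$-decks. By identifying letters one sees that it suffices to consider binary words.

The problem of finding $k(n)$ is due to Kalashnik \cite{Kal}, see also \cite{Man}. Scott \cite{Sco} proved $k(n)=O(\sqrt{n\log n})$. The best previous bounds are
\begin{equation}\label{old}
\exp\big(\Omega(\sqrt{\log n})\big)\;\le\;k(n)\;\le\;O(\sqrt n).
\end{equation}
The lower bound is due to Dud\'{\i}k and Schulman \cite{DS}. The upper bound is due to Krasikov and Roditty \cite{KR}, with a better constant in \cite{FK}. For recent work on decks see \cite{Ang,NP}. The related statistical problem of trace reconstruction has advanced considerably \cite{BVW}, but in a range where far more letters survive.

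To explain the exponent $\frac12$, let $x\ne y$ be binary words with the same $k$-deck. Then
\begin{equation}\label{f}
f(z)=\sum_{t=1}^n (x_t-y_t)z^t
\end{equation}
has a zero of order at least $k$ at $z=1$. For a polynomial of degree $n$ with coefficients $0,\pm1$ this order is $O(\sqrt n)$, and it can be as large as $\Omega(\sqrt{n/\log n})$, see \cite{BEK}. So this property of $f$ cannot give a smaller exponent. Our main result is Theorem~\ref{main}. It shows that
\begin{equation}\label{new}
k(n)\le \lceil n^{1/2-\varepsilon}\rceil
\end{equation}
for an absolute constant $\varepsilon>0$ and all large $n$. The constant is very small and we have not computed it. The order of growth of $k(n)$ remains open.

In the first part of the paper, Sections 2 and 3, we suppose that $x$ and $y$ have the same $k$-deck with $k$ close to $\sqrt n$. We show that wherever the two words are out of step, their prefixes occupy only about $p^2$ states of certain automata which count modulo a prime $p$. In the second part we draw two consequences. By Theorem~\ref{freq} the factors which occur often in these regions consist of few periodic pieces. By Theorem~\ref{runs} there are few long runs. In Section 6 these facts are combined to prove (\ref{new}).

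Several ingredients have known sources. Lemma~\ref{lift} is a non-linear form of the observation that a zero of high order at $1$ forces cyclotomic factors, see Boyd \cite{Boy}. Counting letters in residue classes goes back to Robson \cite{Rob} and Scott \cite{Sco}. Aperiodic factors were used to separate words by Robson and by Chase \cite{Cha}. Further ideas are credited where they occur.

\section{Subsequence Statistics}

We begin with notation. Logarithms are to base $2$, and $n$ is large in terms of all fixed constants. The {\it positions} of $w=w_1\cdots w_n$ are $0,1,\dots,n$. We write $w_{(s,t]}=w_{s+1}\cdots w_t$ for a {\it factor}, $w_{\le s}$ and $w_{<s}$ for prefixes, and $w(z)=\sum w_tz^t$. An integer $\pi\ge1$ is a {\it period} of $w$ if $w_t=w_{t+\pi}$ whenever both letters exist.

Let $\binom wu$ count the occurrences of $u$ as a subsequence of $w$. Write $x\sim_k y$ if $\binom xu=\binom yu$ whenever $|u|\le k$. For words of length $n\ge k$, double counting shows that this means equality of the $k$-decks. The relation is preserved when letters are identified.

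A {\it statistic of degree at most $d$} is a rational linear combination of the functions $w\mapsto\binom wu$ with $|u|\le d$. If $S$ and $S'$ have degrees at most $d$ and $d'$, then $SS'$ is a statistic of degree at most $d+d'$. To see this, classify pairs of occurrences by their union. Further, for any letter $a$ the function $w\mapsto\sum_{t:\,w_t=a}S(w_{<t})$ is a statistic of degree at most $d+1$.

For a Laurent polynomial $g=\sum g_tz^t$ with integer coefficients put $\|g\|=\sum|g_t|$. Let $\ord g$ be its order of vanishing at $z=1$, with $\ord 0=\infty$. This is the least $e$ with $\sum g_tt^e\ne0$. In particular, a non-zero $g$ has more than $\ord g$ terms.

\begin{lemma}\label{cheb}
Suppose that the exponents of $g\neq0$ lie in an interval of length $N$, and let $1\le L\le N$. If at most $D$ other exponents are at distance less than $L$ from the least one, then
\[
\ord g\le D+1+\sqrt{N/L}\,\log\big(2\|g\|N^D\big).
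\]
\end{lemma}

\pf Let the least exponent be $0$ and put $d=\lceil\sqrt{N/L}\log(2\|g\|N^D)\rceil$. The Chebyshev polynomial of degree $d$ for $[L,L+N]$ is bounded by $1$ on this interval. At $0$ its absolute value is at least
\[
\tfrac12\big(1+2\sqrt{L/N}\big)^d\ge\tfrac12\,3^{\,d\sqrt{L/N}}>\|g\|N^D.
\]
Multiply it by $t-t'$ for each exponent $0<t'<L$, and call the result $\varphi(t)$. In $\sum g_t\varphi(t)$ the term $t=0$ outweighs all others together. Hence $\ord g\le D+d$. \dne

Let $\Phi_p=1+z+\dots+z^{p-1}$. The Wronskian argument in the next lemma is a familiar one, compare \cite{KS}.

\begin{lemma}\label{sparse}
Let $g\ne0$ have its exponents in $[0,N]$, where $N\ge2$.

(i) There are at most $\log(\|g\|N^{\ord g})$ primes $p$ for which $\Phi_p$ divides $g$.

(ii) If the exponents lie in $r$ intervals of length at most $L$, where $L\ge1$, then $\ord g=O\big(r^3\sqrt L\,\log(N\|g\|)\big)$.
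\end{lemma}

\pf (i) Let $e=\ord g$. Each such $p=\Phi_p(1)$ divides the value of $g/(z-1)^e$ at $1$, which is the non-zero integer $\sum g_t\binom te$.

(ii) We may write $g=g_1+\dots+g_r$, where the $g_i\ne0$ are supported on disjoint intervals of length at most $L$. Let $h$ be the determinant of the polynomials $(z\frac d{dz})^jg_i$ with $0\le j<r$. Its lowest coefficient is a non-zero multiple of a Vandermonde determinant, so $h\ne0$. Its exponents lie in an interval of length $rL$, and $\log\|h\|=O(r^2\log(N\|g\|))$. Replacing $g_1$ by $g$ does not change $h$, so that $\ord h\ge\ord g-r$. Now apply Lemma~\ref{cheb} to $h$, with separation $1$ and $D=0$. \dne

We now show that letters can be labelled by residues at a small cost in the degree.

\begin{lemma}\label{lift}
Let $q$ be a prime power.

(i) Let $x\sim_k y$ have length $n$, and let $S_1,\dots,S_r$ be integer-valued statistics of degree at most $d$. For $w=x$ and $w=y$, label each letter $w_t$ by the vector $(S_i(w_{<t})\bmod q)_i$. Then the labelled words satisfy $\tilde x\sim_{k'}\tilde y$ with $k'=\lfloor k/(5qd\log n)\rfloor$.

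(ii) Let $g$ have coefficients $0,\pm1$, exponents in $[1,n]$ and order at least $k$. Then the part of $g$ in any residue class modulo $q$ has order at least $\lfloor k/(5q\log n)\rfloor$.
\end{lemma}

\pf Let $q$ be a power of the prime $p$, and let $\Delta$ be the forward difference. If $\chi$ is an integer function of period $q$, then $\Delta^q\chi$ is $p$ times another such function. So Newton's formula $\chi(v)=\sum_j\Delta^j\chi(0)\binom vj$ gives
\begin{equation}\label{newton}
\chi(v)=\sum_{e\ge0}p^e\chi_e(v)\qquad(v=0,1,2,\dots),
\end{equation}
where $\chi_e$ is an integer-valued polynomial of degree less than $(e+1)q$. For each $v$ the sum is finite.

(i) At most $2n$ labels occur. The sum of a random subset of the coordinates separates two given labels with probability at least $\frac12$. Hence $\rho=\lceil2\log 2n\rceil$ such sums separate all labels. After adding multiples of $q$, the corresponding statistics are non-negative on all prefixes. On the prefixes of $x$ and $y$, the indicator of a label is therefore a product of $\rho$ expressions (\ref{newton}) in statistics of degree at most $d$.

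It follows that the number of occurrences in $\tilde w$ of a labelled word of length $j\le k'$ is $\sum_ep^eQ_e(w)$. Here $Q_e$ is an integer-valued statistic of degree at most $(e+j\rho)qd+j$. For $e\le j\log n$ this degree is at most $k$. So the counts for $\tilde x$ and $\tilde y$ are congruent modulo a number greater than $n^j$, and hence equal.

(ii) Let $\chi$ be the indicator of the class, and let $j$ be less than the stated bound. By (\ref{newton}), the sum $\sum g_t\chi(t)t^j$ is divisible by a power of $p$ greater than $n^{j+1}$. Thus it vanishes. \dne

\begin{lemma}\label{heavy}
Let $x\sim_k y$ have length $n$, where $k\ge10$, and let $H\ge n$. Given a partition of the alphabet, one can declare $O(n\log^2H/k^2)$ of its classes to be {\rm heavy}, so that the following holds. If $x_{s+1}$ or $y_{s+1}$ is in a class which is not heavy, then $S(x_{\le s})=S(y_{\le s})$ for every integer-valued statistic $S$ of degree at most $k/2$ with $|S|\le H$ on all prefixes of $x$ and $y$.
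\end{lemma}

\pf Let a class occur at $t_1<\dots<t_r$ in $x$ and at $t'_1<\dots<t'_r$ in $y$. The sum $\sum_jS(x_{<t_j})j^i$ is the value at $x$ of a statistic of degree at most $k/2+i+1$. Hence
\[
g=\sum_j\big(S(x_{<t_j})-S(y_{<t'_j})\big)z^j
\]
has order at least $\lfloor k/2\rfloor$. If $g\ne0$, then Lemma~\ref{cheb} gives $r=\Omega(k^2/\log^2H)$. Call the class heavy if this happens for some $S$. For any other class, taking $S$ to be the length shows that $t_j=t'_j$ for all $j$, and the claim follows. \dne

\section{Some Bounds for Ambiguous Pairs}

Let $x\ne y$ be binary words of length $n$ with $x\sim_k y$, and put $C=\max(n/k^2,\log n)$. For an integer $c$ and a small constant $\eta>0$ we call the pair {\it $\eta$-ambiguous at scale $c$} if
\begin{equation}\label{amb}
C\le c^{\eta}\quad\mbox{and}\quad c\le n^{\eta}.
\end{equation}
We consider such a pair throughout Sections 3 to 5, with $f$ as in (\ref{f}). Let $f_{\le s}$ be the part of $f$ with exponents at most $s$.

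A position $s$ is {\it essential} if $\ord f_{\le s}\le c$. The positions $0$ and $n$ are not essential. A {\it stretch} is a maximal non-empty interval of essential positions together with its two neighbours. The following facts are immediate.
\begin{itemize}
\item If $x_t\ne y_t$ then $[t-1,t]$ lies in a stretch.
\item If $[s_0,s_1]$ is a stretch, then $u=x_{(s_0,s_1]}$ and $v=y_{(s_0,s_1]}$ differ in their first and in their last letter, and $\ord(u(z)-v(z))>c$.
\end{itemize}
An occurrence $w_{(s,t]}$ of a factor in $w\in\{x,y\}$ is {\it inner} if $[s,t]$ is contained in a stretch.

For primes $p$ and $q$, the {\it state} of a binary word $w$ is
\[
Z(w)=\big(\,|w|\bmod p,\ \ w(z)\bmod(q,\,z^p-1)\,\big).
\]
Its first entry is the {\it time} of the state. Appending a letter permutes the states, so that the states form a directed graph with edges labelled $0$ and $1$. A path of length less than $p$ is determined by its two end states. We call a position $s$ {\it $p$-balanced} if $z^p-1$ divides $f_{\le s}$ in $\mathbb Z[z]$.

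\begin{prop}\label{states}
(i) For primes $p\le n^{1/4}$ and $q\le2\log^4n$ there is a set $\cH$ of at most $C^{O(1)}p^2$ states which contains $Z(x_{\le s})$ and $Z(y_{\le s})$ whenever $s<n$ is not $p$-balanced.

(ii) An essential position is $p$-balanced for at most $(c+1)\log n$ primes $p$. Among any $p$ consecutive positions, the $p$-balanced ones form an interval.
\end{prop}

\pf (i) Use Lemma~\ref{lift} to label the letters by the length modulo $p$. In the labelled words, the numbers of ones in the $p$ residue classes are statistics of degree $1$. Use the lemma again to label by these numbers modulo $q$. The degree drops by a factor $O(pq\log^2n)$ in total. Now apply Lemma~\ref{heavy} with $H=n$ and the states as classes. Where a state is not heavy, all $p$ numbers agree for $x$ and $y$.

(ii) The first claim follows from Lemma~\ref{sparse}(i). If $s<s'<s+p$ and both $s$ and $s'$ are balanced, then $f_{\le s}=f_{\le s'}$. This gives the second claim. \dne

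Fix an integer $A\ge2$, put $\Lambda=c^A$, and let $\eta$ be small in terms of $A$. A word of length at most $\Lambda$ is {\it frequent} if it has at least $\Lambda^2$ inner occurrences in $x$, or at least $\Lambda^2$ in $y$. Otherwise it is {\it rare}. Factors of frequent words are frequent.

\begin{corollary}\label{few}
Only $\Lambda^{O(1)}$ words of length at most $\Lambda$ have an inner occurrence. Hence there are only $\Lambda^{O(1)}$ inner occurrences of rare words.
\end{corollary}

\pf Remove the first and last letter, so that both end positions are essential. For some prime $p\in[\Lambda^3,2\Lambda^3]$ neither is $p$-balanced. The word is then determined by $p$ and two states in $\cH$, where $q=2$. \dne

\section{Frequent Factors}

In this section $\delta>0$ is a constant which is small in terms of $A$, and $\eta$ is small in terms of $A$ and $\delta$. We put $m=\lceil c^\delta\rceil$ and $P_0=c^{1.1}$.

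\subsection{Anchors}

For $P_0\le P\le\Lambda^2$ set
\[
\ell=3\lfloor P/(3\log^3n)\rfloor\quad\mbox{and}\quad W=\ell\lceil\log^2n\rceil .
\]
A {\it window} is a factor of length $\ell$. It is {\it periodic} if it has a period at most $\ell/3$, and {\it aperiodic} otherwise. Occurrences of the same aperiodic window are more than $\ell/3$ apart. A position of a word $u$ is called periodic or aperiodic according to the window which ends there. A {\it kink} is an aperiodic position immediately after a periodic one.

Suppose that the window ending at $t-1$ has period $\pi\le\ell/3$, and that some window ending in $[t,t+\ell/3)$ has period $\pi'\le\ell/3$. Then
\[
u_t=u_{t-\pi'}=u_{t-\pi'-\pi}=u_{t-\pi}.
\]
Hence the period $\pi$ continues exactly until the next kink, and kinks are at least $\ell/3$ apart. Also, a word of length at least $\ell$ without aperiodic windows has a period at most $\ell/3$.

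The next lemma reduces the number of states from about $P^2$ to about $P$, by looking only at selected positions. It uses heavy paths as in \cite{ST} and a random selection as in \cite{KK}. For an occurrence $u=w_{(T,T+|u|]}$, which we identify with $T$, write $Z(T,i)=Z(w_{\le T+i})$.

\begin{lemma}\label{anchors}
Let $u$ be frequent, and let $I$ be a non-empty list of aperiodic positions of $u$, at distance at least $3W$ from its ends. To each prime $p\in[P,2P]$ assign a prime $q\le2\log^4n$. Then, for some $K=C^{O(1)}$, each $i\in I$ can be given at most $K$ {\rm anchors} in $[i-W,i+W]$ with the following properties.

(i) The offsets of the anchors from $i$ depend only on $u_{(i-3W,i+3W]}$.

(ii) For all but a proportion $o(1)$ of the primes $p$ there are a set $\cT$ of at least $P/K$ occurrences of $u$, distinct modulo $p$, and a set $\cS$ of at most $KP$ states, such that for all but a proportion $o(1)$ of the pairs $(T,i)\in\cT\times I$ some anchor $a$ of $i$ has $Z(T,a)\in\cS$.
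\end{lemma}

\pf We attach {\it tags} to each position $j$ of $u$. These are the window ending at $j$, if it is aperiodic, and the integers $j-t$ for all kinks $t$ with $|j-t|\le W$. Each position has $O(\log^2n)$ tags, and each tag belongs to $O(\log^2n)$ positions in $[i-W,i+W]$.

Fix $p$. We give each state $Z\in\cH$ a list of $O(\log n)$ tags. Let $r\in[0,p)$ be the time of $Z$, and let $\lambda(Z)$ be the number of paths in $\cH$ of length at most $r$ which end at $Z$. These paths have distinct starting points, so $\lambda(Z)\le|\cH|$. If $r>0$, then $\lambda(Z)-1$ is the sum of $\lambda$ over the predecessors of $Z$ in $\cH$. In this case {\it prefer} a predecessor with the largest $\lambda$. Then $\lambda$ increases along each step in $\cH$ which does not arrive at time $0$, and it at least doubles if the step is not preferred. Let $v(Z)$ be the word of the path of $\ell$ preferred steps ending at $Z$, if this path exists. Put $v(Z)$ on the list of $Z$.

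If $v(Z)$ is periodic, let $Z^+$ be the state reached from $Z$ by continuing its period for $W$ letters. For each time $r$ consider the set which consists of these $Z^+$, with $Z$ of time $r$, and of the states in $\cH$ of time $r+W$. From each member read off the coefficients of $z^{r+1},\dots,z^{r+W}$. Call $h$ {\it critical} for a member if the number of members agreeing with it in the first $h$ places is at most half of the number for $h-1$ places. A member has $O(\log n)$ critical values. If two members first differ in place $h$, then $h$ is critical for one of them. For $Z\in\cH$, add to its list the tags $-h$ with $h$ critical for $Z^+$, and the tags $W-h$ with $h$ critical for $Z$.

Now fix an inner occurrence $T$ and $i\in I$. Assume that at most $\ell/2$ of the positions within $2W$ of $T+i$ are $p$-balanced. We claim that at least $\ell/2$ positions $j\in[i-W,i+W]$ have a tag on the list of $Z(T,j)$.

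By Proposition~\ref{states}, the path of $u$ lies in $\cH$ within distance $2W$ of $i$, except on one interval of at most $\ell/2$ positions. Away from this interval all but $O(\log n)$ of its steps are preferred. So $v(Z(T,j))$ is the window ending at $j$ for all but $O(\ell\log n)$ positions $j\in(i-W,i)$. Choose $\ell$ positions with this property. At least half of them also have $Z(T,j+W)\in\cH$. Consider such a $j$. If it is aperiodic, then its window is the required tag. Otherwise let $j+h\le i$ be the next kink. The states $Z(T,j)^+$ and $Z(T,j+W)$ first differ in place $h$. Hence either the tag $-h$ of $j$, or the tag $W-h$ of $j+W$, is on the appropriate list. This proves the claim, which provides $\Omega(\ell/\log^2n)$ distinct tags.

Select each possible tag independently with probability $\log^3n/\ell$. The anchors of $i$ are the positions in $[i-W,i+W]$ with a selected tag. Their expected number is $O(\log^7n)$, and we discard them if there are more than $K$. Let $\cS$ consist of the states with a selected tag on their list. Its expected size is at most $C^{O(1)}P$, and we replace it by the empty set if it is larger than $KP$. For suitable $K$, each of these two events has probability $o(1)$. So has the event that none of the tags in the claim is selected.

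Finally, fix $\lceil P/\log^3n\rceil$ inner occurrences in one of $x,y$, and choose $p$ at random among the $\Omega(P/\log n)$ primes. A given $T$ is congruent to another one with probability $O(1/\log n)$. We keep in $\cT$ those which are not. By Proposition~\ref{states}(ii) and Markov's inequality, the assumption in the claim fails with probability $O(c\log^4n/P)=o(1)$. So for some selection of tags the total probability of failure, over $p$, $T$ and $i$, is $o(1)$. This gives (ii), and (i) is clear. \dne

\subsection{Words without tandems}

Let $\ell_0$ be the value of $\ell$ for $P=P_0$. A {\it tandem} is a factor $U^m$ where $U$ is primitive, that is, not a proper power, and $|U|>\ell_0/3$. Its least period is $|U|$. Let $\ap(u)$ be the largest number of disjoint aperiodic windows in $u$, for the given $P$. Clearly
\[
\ap(u)+\ap(v)\le\ap(uv)\le\ap(u)+\ap(v)+1 .
\]

\begin{lemma}\label{dense}
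If $u$ is frequent, has no tandem and has length at most $P^{3/2}$, then $\ap(u)<m^3$.
\end{lemma}

\pf Suppose not, and put $\mu=m^2$ and $b=\lceil12A/\delta\rceil$. Passing to a prefix, we write $u=v_0u_1v_1\cdots u_bv_b$ with $\ap=\mu$ for every piece. In $u_j$ choose a set $I_j$ of $\lceil\mu/2\rceil$ aperiodic positions, at least $\ell$ apart and at least $3W$ from the ends of $u_j$. Apply Lemma~\ref{anchors} to their union, with $q=2$. Let $J_j$ consist of $I_j$ and its anchors, so that $\mu/2\le|J_j|\le2K\mu$.

A {\it plan} is a choice of $a_j,a_j'\in J_j$ for $1\le j\le b$. Its word is
\[
u_{(0,a_1]}\,u_{(a_1',a_2]}\cdots u_{(a_b',|u|]} .
\]
This word has length at most $2P^{3/2}$ and has $\ap=O(b\mu)$. Choose a plan uniformly at random, and then a second one uniformly among the plans whose words have the same length. Choose a prime $p\in[P,2P]$ at random. Let $\beta$ be the probability that the two words have the same state. We bound $\beta$ in two ways.

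First we count the plans with a given word. Suppose that $v_j$ occurs twice in this word, at distance $d$. Then $d$ is a period of $v_j$. As $v_j$ has no tandem and its least period exceeds $\ell/3$, we have $|v_j|<md$. So the factor between the two starting points has $\ap\ge\mu/m-1$. Hence $v_j$ occurs only $O(bm)$ times. The locations of $v_1,\dots,v_b$ in the word determine all differences $a_j-a_j'$. Therefore a given word arises from a proportion at most $(O(b)/m)^b\le P^{-3}$ of the plans. Summing over the lengths, our two words are equal with probability at most $2P^{-3/2}$.

If the words are distinct, then their difference is a non-zero polynomial over $\mathbb F_2$ of degree at most $2P^{3/2}$. The $\Phi_p$ are pairwise coprime over $\mathbb F_2$, so only $O(\sqrt P)$ of them divide it. Thus
\begin{equation}\label{upper}
\beta=O(P^{-1/2}\log n).
\end{equation}

Next fix a prime as in Lemma~\ref{anchors}(ii). For $(T,i)\in\cT\times I_j$ let $a(T,i)$ be an anchor of $i$ whose state is in $\cS$, or $i$ itself if there is none. Partition $\cT\times I_j$ according to $Z(T,a(T,i))$. As $|\cS|\le KP$, all but a proportion $o(1)$ of the pairs lie in classes of size at least $\mu/(2K^2\log n)$. Call these classes large.

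Choose $T_0\in\cT$ at random. For $j=1,\dots,b$ choose $i_j\in I_j$ at random, and then $(T_j,i_j')$ at random in the class of $(T_{j-1},i_j)$. Each $T_j$ is uniform on $\cT$. So for some $T_0$ all $b$ classes are large with probability at least $\frac12$. From this $T_0$ there are at least $\frac12\big(\mu^2/(4K^2\log n)\big)^b$ trajectories.

A trajectory gives the plan $a_j=a(T_{j-1},i_j)$, $a_j'=a(T_j,i_j')$, and we call such plans {\it valid}. A plan determines the $T_j$, since these are distinct modulo $p$. It leaves $O(\log^2n)$ choices for each $i_j$ and $i_j'$. Hence a proportion at least $C^{-O(b)}$ of the plans is valid.

The word of a valid plan leads from $Z(T_0,0)$ to $Z(T_b,|u|)$, and its length determines $T_b$. So the words of valid plans of equal length have equal states. By the Cauchy--Schwarz inequality, both of our random plans are valid with probability at least $C^{-O(b)}$. Thus $\beta\ge C^{-O(b)}$, which contradicts (\ref{upper}) when $\eta$ is small. \dne

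\begin{corollary}\label{pieces}
A frequent word without tandems is a concatenation of $m^{O_A(1)}$ words, each having a period at most $P_0$.
\end{corollary}

\pf Put $P_{j+1}=P_j^{5/4}$, and define $\ell_j$ and $\ap_j$ accordingly. After $O_A(1)$ steps we have $\ell_j>\Lambda$, and then $\ap_j(u)=0$. Consider any earlier $j$. By choosing disjoint aperiodic windows greedily, split $u$ into at most $2\ap_{j+1}(u)+1$ pieces, each with least period $\pi\le\ell_{j+1}$. If $\pi\le\ell_0/3$, then the piece has $\ap_j=0$. Otherwise its length is less than $m\pi\le P_j^{3/2}$, and Lemma~\ref{dense} applies. Hence $\ap_j(u)\le m^3(2\ap_{j+1}(u)+1)$, and so $\ap_0(u)=m^{O_A(1)}$. Splitting once more, with windows of length $\ell_0$, gives the result. \dne

\subsection{The structure of frequent words}

A tandem $U^m=u_{(i,i+m\pi]}$ determines the infinite word $u_{\le i}UUU\cdots$. Its generating series
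\[
\kappa=u_{\le i}(z)+z^iU(z)/(1-z^\pi)
\]
is the {\it axis} of the tandem. We call $u$ {\it simple} if all its tandems have the same axis. Factors of simple words are simple.

A simple word can be written as
\begin{equation}\label{shape}
u=v\,U^e\,v',\qquad\mbox{where $v$, $U$ and $v'$ have no tandems.}
\end{equation}
Indeed, if there is a tandem, let $U^e$ be the maximal power which starts at the first one. All tandems have the same least period $|U|$, so there is none in $U$. If there were one in $v'$, then $u$ would follow the axis to the end of that tandem, and $v'$ would start with $U$.

Call an integer polynomial $g$ of degree $O(n)$ {\it thin} if its exponents lie in $m^{O_A(1)}$ intervals of length $m^{O_A(1)}P_0$, and $\log\|g\|\le m^{O_A(1)}$. Sums and products of a bounded number of thin polynomials are thin. If $v$ is as in Corollary~\ref{pieces}, with periods $\pi_i$, then $\prod(1-z^{\pi_i})$ and $v(z)\prod(1-z^{\pi_i})$ are thin. By (\ref{shape}) it follows that $u(z)$ is a quotient of thin polynomials whenever $u$ is frequent and simple. By Lemma~\ref{sparse}(ii), for small $\delta$, a non-zero polynomial $g$ which is such a quotient satisfies
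\begin{equation}\label{thin}
\ord g\le m^{O_A(1)}\sqrt{P_0}\le c^{0.9}.
\end{equation}

\begin{lemma}\label{simple}
Every frequent word is simple.
\end{lemma}

\pf Let $u$ be a shortest counterexample, with tandems of periods $\pi,\pi'$ and axes $\kappa\ne\kappa'$. Put $\gamma=(1-z^\pi)(1-z^{\pi'})$ and $g=\gamma(\kappa'-\kappa)$. Then $g$ is a non-zero polynomial with $\|g\|=O(n)$. The words which define the axes are proper factors of $u$, and so (\ref{thin}) holds for $g$.

Take $P=P_0$. By Lemma~\ref{sparse}(i), all but a proportion $o(1)$ of the primes $p\in[P,2P]$ satisfy $g(\zeta)\ne0$ and $p\nmid\pi\pi'$, where $\zeta=e^{2\pi\mathrm i/p}$. The norm of $g(\zeta)$ has absolute value at most $\|g\|^{p-1}$. So it is divisible by $q^{(p-1)/2}$ for only $O(\log n)$ primes $q$. Assign to $p$ a prime $q\in[\log^4n,2\log^4n]$ which is not among them.

A tandem has aperiodic positions, as its least period exceeds $\ell_0/3$. In the first tandem choose $\lfloor m/2\rfloor$ of them, in a progression of difference $\pi$ and at least $3W$ from the ends. Do the same in the second tandem, and apply Lemma~\ref{anchors}. Fix a prime $p$ with all the above properties. For $T\in\cT$, occurring in $w\in\{x,y\}$, define
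\[
\xi(T)=\gamma\cdot\big(w_{\le T}(z)+z^T\kappa\big),\qquad\xi'(T)=\xi(T)+z^Tg .
\]
These are integer polynomials, and we regard them modulo $(q,\Phi_p)$.

The anchors in the first tandem have the form $a+h\pi$, with at most $K$ values of $a$ and $0\le h<m$. With $s=T+a+h\pi$ we have
\[
w_{\le T}(z)+z^T\kappa=w_{\le s}(z)+z^sU_a(z)/(1-z^\pi),
\]
where the rotation $U_a$ of $U$ depends only on $a$. So the pair $\big(a,Z(T,a+h\pi)\big)$ determines $\xi(T)$. All but a proportion $o(1)$ of the $T$ give at least $m/4$ such pairs with state in $\cS$. These pairs are distinct, since $p\nmid\pi$ and $m<p$. For these $T$ the function $\xi$ therefore takes at most $4K^2P/m$ values. The same holds for $\xi'$, using the second tandem.

We obtain a bipartite multigraph with at most $8K^2P/m$ vertices and at least $P/(2K)$ edges $\{\xi(T),\xi'(T)\}$. As $m\ge32K^3$, it has a subgraph of minimum degree $3$, and hence a cycle of length $O(\log n)$. The alternating sum along this cycle shows that $q$ divides $g(\zeta)\sigma$ in $\mathbb Z[\zeta]$, where $\sigma=\sum\pm\zeta^{T}$ has $O(\log n)$ terms. The exponents are distinct modulo $p$, so $\sigma\ne0$. By the choice of $q$, the norm of $\sigma$ is divisible by $q^{(p-1)/2}\ge(\log^2n)^{p-1}$. But its absolute value is at most $(O(\log n))^{p-1}$, a contradiction. \dne

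From Lemma~\ref{simple}, Corollary~\ref{pieces}, (\ref{shape}) and (\ref{thin}) we obtain:

\begin{theorem}\label{freq}
For every $A\ge2$ there is $\eta>0$ such that the following holds for $\eta$-ambiguous pairs at scale $c$.

(i) Every frequent word has the form $vU^ev'$, where each of $v$, $U$ and $v'$ is a concatenation of at most $c$ words with periods at most $c^2$.

(ii) If $u$ and $v$ are frequent or empty and $|t|\le n$, then $u(z)-z^tv(z)$ is zero or has order less than $c-1$.
\end{theorem}

\section{Long Runs and Integer Points on Curves}

We say that a run $x_{(s,t]}$ contains the positions $s,\dots,t-1$.

\begin{theorem}\label{runs}
There are absolute constants $\eta_0>0$ and $B$ such that, for an $\eta_0$-ambiguous pair at scale $c$, at most $c^B$ maximal runs of zeros in $x$ contain $c^B$ or more essential positions.
\end{theorem}

The proof takes up this section. A number is {\it small} if it is at most $c^{O(1)}$, with an absolute implied constant. Thus $n/k^2$ and $\log n$ are small. We take $\eta_0$ so small that all small numbers below are less than $n^{0.01}$. An integer polynomial is small if its degree and the logarithm of its largest absolute coefficient are small. Resultants of small polynomials are small. By Gelfond's inequality \cite[Lemma 1.6.11]{BG}, so are their factors.

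\subsection{The ends of runs lie on a curve}

Put $\phi(t)=\sum_{e=0}^c(3n^{c+1}t)^e$. For $w\in\{x,y\}$ attach to the position $s$ the {\it point} $(s,R,M)$, where
\[
R=\sum_{t\le s}w_t\quad\mbox{and}\quad M=\sum_{t\le s}w_t\phi(t).
\]
The coordinates are statistics of degree at most $c+1$. As $|\sum_{t\le s}f_tt^e|\le n^{c+1}$ for $e\le c$, the values of $M$ for $x$ and $y$ differ exactly at the essential positions. At all other positions the two points coincide. So over each stretch the points of $x$ and $y$ form a closed {\it loop}.

The next lemma is an inverse sieve argument of the kind introduced in \cite{HV,Wal}.

\begin{lemma}\label{surface}
There is a small non-zero $F\in\mathbb Z[X,Y,V]$ which vanishes at all points of all loops.
\end{lemma}

\pf For a small prime $q$, label the letters by $(s,R,M)$ modulo $q$. Apply Lemmas~\ref{lift} and~\ref{heavy} with $S=M$ and $\log H=O(c^2\log n)$. This shows that the points at essential positions lie in at most $c^7q^2$ classes modulo $q$. Every other point of a loop is one step away from such a point. So, with $E=c^8$, the loops occupy at most $Eq^2$ classes. Their coordinates are at most $2^E$.

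Put $d=200E^3$ and $q_0=8Ed$, and let $\Theta\ge2^{q_0}$ be the product of the primes up to $q_0$. There are more than $\Theta^{d^3/2}$ polynomials with degree at most $d$ in each variable and integer coefficients in $[0,\Theta^{1/2}]$. Modulo $\Theta$ they induce at most $\Theta^{Eq_0^2}<\Theta^{d^3/2}$ functions on the loops. Let $F$ be the difference of two which induce the same function. Its values on the loops are multiples of $\Theta$, and have absolute value at most $(d+1)^3\Theta^{1/2}2^{3Ed}<\Theta$. \dne

Let $D=\deg F$. We use Section 4 with an absolute constant $A$ such that $\Lambda\ge2D+2$. Then $\Lambda$ is small.

Let $G\in\mathbb Z[Y,V]$ be an irreducible factor of $F$ which involves $V$ but not $X$. Along a run of zeros both $R$ and $M$ are constant. A {\it segment} is a maximal run of zeros in $x_{(s_0,s_1]}$ or $y_{(s_0,s_1]}$, for some stretch $[s_0,s_1]$, on which $G(R,M)=0$.

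\begin{lemma}\label{curve}
There is a small non-zero polynomial in $\mathbb Z[X,Y]$ which vanishes at $(s,R)$ for each end point $(s,R,M)$ of each segment.
\end{lemma}

\pf By Corollary~\ref{few}, only a small number of end points lie within distance $\Lambda$ of an inner occurrence of a rare word. We cover these by linear factors. Consider any other end point. Its stretch is longer than $\Lambda$. For otherwise the factors of $x$ and $y$ on the stretch would be frequent, contrary to Theorem~\ref{freq}(ii).

Walk $2D+2$ steps along the loop, away from the segment. The first step crosses a letter $1$. This holds also at the end of a stretch, where $x$ and $y$ differ. The walk changes its direction in time at most once. Let $z^sg_i(z)$ be the sum of $\pm z^t$ over the ones $w_t$ crossed in the first $i$ steps, with the sign $+$ for forward steps. Then $g_i\ne0$ for $i\ge1$. Indeed, before a turn all signs agree, and after a turn the index at the end of the stretch has coefficient $\pm1$. Up to sign and shift, $g_i$ has the form considered in Theorem~\ref{freq}(ii). Hence
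\begin{equation}\label{gi}
\ord g_i<c-1 .
\end{equation}
After $i$ steps we are at $\tau_i(s,R,M)$, where $a_i$ is the change of time and
\[
\tau_i(X,Y,V)=\Big(X+a_i,\ \ Y+g_i(1),\ \ V+\sum_tg_{i,t}\,\phi(X+t)\Big).
\]
This is a polynomial automorphism.

Suppose that $G$ divides $F\circ\tau_i$ for all $i$. Then each $G\circ\tau_i^{-1}$ is an irreducible factor of $F$. There are $D+1$ consecutive indices $i\ge1$ between which the walk does not turn. For two of them, say $i<j$, these factors are proportional. Put $g=z^{-a_i}g_i-z^{-a_j}g_j$. Since $G$ involves $V$ but not $X$, the polynomial $\sum_tg_t\phi(X+t)$ must be constant. If $\ord g\le c$, then this polynomial has degree $c-\ord g$. So $\ord g\ge c$.

In particular $g_i(1)=g_j(1)$, so that only zeros are crossed between steps $i$ and $j$. But then $g=(z^{-a_i}-z^{-a_j})g_i$ with $a_i\ne a_j$, and this contradicts (\ref{gi}).

So $G$ does not divide some $F\circ\tau_i$. Their resultant with respect to $V$ is small and non-zero, and it vanishes at $(s,R)$. By Corollary~\ref{few} only a small number of maps $\tau_i$ can occur. We take the product of the resultants. \dne

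\subsection{From curves to lines}

A finitely supported function $\nu:\mathbb Z^2\to\mathbb Z$ is a {\it relation of degree $d$} if $\sum\nu(s,j)\varphi(s,j)=0$ for all polynomials $\varphi$ of degree at most $d$. If $\nu\ne0$, then its support has more than $d$ points.

We use two known bounds for the number of integer points of size at most $N$ on a plane curve which is defined and irreducible over $\mathbb Q$. For degree $d$ this number is $O(d^4N^{1/d}\log N)$. This is the Bombieri--Pila bound \cite{BP} in the uniform version of \cite{CCDN}. (A curve which is not absolutely irreducible has at most $d^2$ rational points.) For the curve $aX^2+bY^2=e$, with integers $abe\ne0$, the number is $(|abe|N)^{o(1)}$, see \cite[Lemma 3.5]{VW}.

\begin{lemma}\label{lines}
Let $\nu\ne0$ be a relation of degree $k/3$, with $\log\max|\nu|$ small. Suppose that its support lies in $[0,2n]^2$ and on an irreducible curve given by a small polynomial. Then this curve is a line, and its primitive direction vector has small entries.
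\end{lemma}

\pf The support has $N>k/3>n^{0.49}$ points. By the first bound the degree is at most $2$. A conic is determined by five of these points, so it has an equation with coefficients $n^{O(1)}$. After completing squares, the second bound excludes ellipses and hyperbolas.

A parabola is parametrized by an integer linear form $t(X,Y)$ with coefficients $n^{O(1)}$. Points with parameters $t_1<t_2<t_3$ span a triangle of area $(t_2-t_1)(t_3-t_2)(t_3-t_1)/L^3$, for some constant $L>0$. For integer points this area is at least $\frac12$, so that $t_3-t_1\ge L$. Let $T$ be the length of the range of $t$ on the support. The first, middle and last point span an area $\Omega(NT^2/L^2)$. As this area is $O(n^2)$, we get $T/L=O(n/\sqrt N)$. Now apply Lemma~\ref{cheb} to $\sum\nu(s,j)z^{t(s,j)}$, with separation $\max(L,1)$ and at most one close exponent. It gives $k\le c^{O(1)}n^{1/2}N^{-1/4}$, which is false.

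So the curve is a line. If $L$ is the larger absolute entry of its direction, then one coordinate takes values at least $L$ apart on the support. Lemma~\ref{cheb} gives $k\le c^{O(1)}\sqrt{n/L}$, and so $L$ is small. \dne

{\it Proof of Theorem~\ref{runs}:}\quad Call a maximal run of zeros in $x$ long if it contains $c^B$ essential positions, where $c^B>D$. Then $F(X,R,M)$ vanishes identically in $X$ for the values $R,M$ of this run. Distinct runs have distinct {\it heights} $R$.

By B\'ezout's theorem, an irreducible factor of $F$ which involves $X$ vanishes on at most $D^2$ of these lines. The same bound holds for the lines common to two distinct factors, and for a factor in $Y$ alone. So it suffices to fix a factor $G$ as above, to let $Q$ be the product of the other distinct irreducible factors, and to bound the number of long runs with $G(R,M)=0$ and $Q(X,R,M)\ne0$.

{\it Step 1: A relation in the plane.} For $i\in\{0,1\}$ let $E_i(s,j)$ be the sum of $\pm Q(s,j,M)M^i$ over the segments of height $j$ which contain the position $s$. The sign is $+$ for $x$ and $-$ for $y$. For $\deg\varphi\le k/2$, the sum of $Q(s,R,M)M^i\varphi(s,R)$ over all $s$ with $w_{s+1}=0$ is a statistic of degree at most $k$. Its terms outside the stretches are the same for $x$ and $y$. Inside the stretches $Q$ vanishes wherever $G$ does not. Hence $E_i$ is a relation of degree $k/2$. We note that
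\begin{equation}\label{two}
\mbox{for each $s$ there are at most two $j$ with $E_i(s,j)\ne0$.}
\end{equation}
At an essential position the two values of $M$ differ. So for each of our long runs, $E_0$ or $E_1$ has at least $(c^B-D)/2$ non-zero entries at its height. It is therefore enough to prove the following for $E=E_0$ and $E=E_1$: {\it apart from a small number of heights $j$, the row $E(\cdot,j)$ has a small number of non-zero entries.} The constants here do not depend on $B$, and $B$ is chosen last.

Let $\nu$ be the backward difference of $E$ of order $D+1$ in $s$. It is again a relation of degree $k/2$. It is supported within distance $D$ of the ends of the segments. By Lemma~\ref{curve} its support lies on a curve $H_1\cdots H_r=0$, with distinct irreducible $H_a$ and a small product. Put $H_a^*=\prod_{a'\ne a}H_{a'}$. Then $\nu H_a^*$ is a relation of degree $k/3$ supported on $H_a=0$. If it is non-zero, Lemma~\ref{lines} applies. If it is zero, then the support of $\nu$ meets $H_a=0$ only at intersections with other components.

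So, outside a small set $\mathcal J$ of heights, $\nu$ is supported on a small number of lines $\mathcal L$, given by $s=\theta_{\mathcal L}j+\sigma_{\mathcal L}$. Each has an integer point in $[0,2n]^2$, and $\theta_{\mathcal L}$ has small numerator and denominator. Write $\nu_{\mathcal L}(j)$ for the value of $\nu$ on $\mathcal L$ at height $j$, taken to be $0$ at non-integer points. Add to $\mathcal J$ the heights at which two non-parallel lines are less than $4D$ apart. For $j\notin\mathcal J$ we have
\begin{equation}\label{inv}
E(s,j)=\sum_{\mathcal L:\ \theta_{\mathcal L}j+\sigma_{\mathcal L}\le s}\nu_{\mathcal L}(j)\binom{s-\theta_{\mathcal L}j-\sigma_{\mathcal L}+D}{D}.
\end{equation}
So in each gap between consecutive lines the row is given by a polynomial of degree at most $D$. Call the gap {\it occupied} if this polynomial is non-zero. The two unbounded gaps are not occupied. An occupied gap of length $\Gamma\ge4D$ has at least $\Gamma/2$ non-zero entries, and so $\Gamma\le2n$.

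{\it Step 2: Non-parallel lines.} A gap of length $\Gamma$ between two non-parallel lines lies within distance $c^{O(1)}\Gamma$ of their intersection. By (\ref{two}), for each dyadic range of $\Gamma$ it is occupied at only a small number of heights. Add all these heights to $\mathcal J$, which remains small.

{\it Step 3: Parallel lines.} Consider two lines which are neighbours among those with a given $\theta$. Let their horizontal distance be $\Gamma\ge4D(1+|\theta|)$. Let $b$ be the denominator of $\theta$. For $0\le i\le D$ define the integers
\[
e_i(j)=\sum\nu_{\mathcal L}(j)\,(b\sigma_{\mathcal L})^i,
\]
where the sum is over the left one of our two lines and all lines parallel to it further left.

For $j\notin\mathcal J$ the lines cross the row in maximal blocks of consecutive parallel lines. By Step 2 the polynomials in (\ref{inv}) sum to zero over each block. So their sum over the lines which occur in $e_i$ is non-zero exactly when our two lines bound an occupied gap in this row. By Taylor's formula, this is the case exactly when some $e_i(j)\ne0$.

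Let $\omega(j)$ be the product of all $j-j'$ with $j'\in\mathcal J$ and of the restrictions of the $H_a^*$ to their respective lines $\mathcal L$, with denominators cleared. This is a small non-zero polynomial. As each $\nu H_a^*$ is a relation, the polynomial
\[
g=\sum_j\omega(j)e_i(j)z^j
\]
has order at least $k/4$. Also $\log\|g\|$ is small if $g\ne0$. As $j$ ranges over an interval of length $L=\Gamma/(1+|\theta|)$, the gap stays within an interval of length $2\Gamma$. By (\ref{two}) at most $9$ of these $j$ are exponents of $g$. So if $g\ne0$, then Lemma~\ref{cheb} gives $k\le c^{O(1)}\sqrt{n/L}$, and $\Gamma$ is small.

Hence, at every height with $\omega(j)\ne0$, all occupied gaps have small length. This is what we had to prove. \dne

\section{The Asymptotic Behaviour of $k(n)$}

By Theorem~\ref{freq} a long frequent word contains a long periodic factor. Adding a periodic sequence to both $x$ and $y$ turns this factor into a run of zeros, and then Theorem~\ref{runs} applies.

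\begin{theorem}\label{main}
There is an absolute constant $\varepsilon>0$ such that, for all sufficiently large $n$, every word of length $n$ is determined by its $\lceil n^{1/2-\varepsilon}\rceil$-deck.
\end{theorem}

\pf Let $\eta_0\le1$ and $B\ge1$ be as in Theorem~\ref{runs}. Put $B'=\lceil8B/\eta_0\rceil$ and $A=6B'^2$, and let $\eta$ be given by Theorem~\ref{freq} for this $A$. Let $\alpha>0$ be small in terms of these constants. Put $c=\lceil n^\alpha\rceil$, $\Lambda=c^A$ and $\varepsilon=\alpha\eta/2$. Suppose that $x\ne y$ are binary with $x\sim_k y$ and $k\ge n^{1/2-\varepsilon}$. This pair is $\eta$-ambiguous at scale $c$.

Let $w$ be an infinite binary sequence of period $\pi\le\Lambda$, and put $\Pi=c\pi$. A {\it long interval} for $w$ is a maximal interval on which $x$ agrees with $w$, or on which $y$ agrees with $w$, and which contains at least $\Pi^{B'}$ essential positions. We claim that there are at most $2\Pi^{B'}$ long intervals for $w$.

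The number $\pi$ has at most $(1+o(1))\log\Pi/\log\log n$ distinct prime factors, since $n^\alpha\le\Pi\le n$. Apply Lemma~\ref{lift}(i) to the length, modulo each of the maximal prime powers dividing $\pi$ in turn. The degree drops by a factor at most $\Pi^{2+o(1)}$. So the sums $x'=x+w$ and $y'=y+w$ modulo $2$ satisfy $x'\sim_{k'}y'$ with $k'\ge k/\Pi^3$. Thus $x',y'$ is $\eta_0$-ambiguous at scale $c'=\lceil\Pi^{7/\eta_0}\rceil$, as $\alpha$ is small.

Let $f'=x'(z)-y'(z)$. The coefficients of $f$ and $f'$ differ by signs of period $\pi$. If $\ord f'_{\le s}>c'$, then repeated use of Lemma~\ref{lift}(ii) gives $\ord f_{\le s}\ge c'/\Pi^3>c$. So positions which are essential for $x,y$ are essential for $x',y'$. The claim now follows from Theorem~\ref{runs}, as $c'^B\le\Pi^{B'}$.

Next, every frequent word $vU^ev'$ of length $\Lambda$ has a factor with some period $\pi$ and length greater than $(c\pi)^{B'}$. This is clear if one of the pieces in Theorem~\ref{freq}(i) is longer than $c^{3B'}$. Otherwise $v$, $U$ and $v'$ have length at most $c^{3B'+1}$, and $U^e$ is such a factor. Hence every inner occurrence of a frequent word of length $\Lambda$ meets a long interval of the same word $x$ or $y$. By Corollary~\ref{few} only $\Lambda^{O(1)}$ sequences $w$ arise in this way.

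Let $\mathcal X$ consist of the ends of the long intervals for these $w$, and of the starting points of all inner occurrences of rare words. Then $|\mathcal X|=\Lambda^{O(1)}$. Consider
\[
g=f(z)\prod_{\pi=1}^{\Lambda}(1-z^\pi),
\]
and let $t$ be at distance more than $3\Lambda^2$ from $\mathcal X$. We show that $g_t=0$. This is clear if $[t-\Lambda^2,t]$ meets no stretch. Otherwise it meets a stretch of length greater than $\Lambda$, since by Theorem~\ref{freq}(ii) a shorter stretch carries a rare word. So $x$ and $y$ both have inner factors of length $\Lambda$ within distance $2\Lambda^2$ of $t$. These are frequent, and so they meet long intervals. As their ends belong to $\mathcal X$, these intervals cover $[t-\Lambda^2,t]$. Thus both $x$ and $y$ have a period at most $\Lambda$ there, and $g_t=0$.

So $g$ is a non-zero polynomial with $\Lambda^{O(1)}$ terms. For small $\alpha$ this is fewer than $k$ terms. But $\ord g\ge\ord f\ge k$, a contradiction. \dne

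\begin{corollary}
For large $k$, two distinct positive words which represent the same element of a free nilpotent group of class $k$ have length at least $k^{2+\varepsilon}$.
\end{corollary}

\pf Send each generator $a$ to $1+X_a$, with non-commuting variables $X_a$. The coefficients of the image of a positive word $w$ are the numbers $\binom wu$. Commutators of weight $k+1$ are mapped to $1$ modulo terms of degree greater than $k$. So the two words satisfy $x\sim_k y$, and in particular they have a common length $n>k$. By Theorem~\ref{main} we have $k<n^{1/2-\varepsilon}$. \dne

\end{document}
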